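# Finite-time singularities of the Laplacian flow and exact G₂-structures on compact manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Laplacian flow of closed G₂-structures can become singular in finite time on a compact manifold. This happens even for initial data joined, through cohomologous closed G₂-structures, to a torsion-free structure with holonomy G₂. We also construct compact 7-manifolds carrying exact G₂-structures.

## 1. Introduction

Bryant [Br] introduced the Laplacian flow $\partial_t\varphi=\Delta_\varphi\varphi$ in order to deform a closed G₂-structure on a compact manifold to a torsion-free one in the same cohomology class. Lauret [L1] calls long-time existence and convergence the main natural problem for this flow. He also asks whether compact closed expanding solitons exist. The 3-form of such a soliton would be exact.

**Previous results on singularities.** On compact manifolds the flow exists uniquely for a short time [BX], continues while the curvature is bounded [LW1], and converges if it starts close to a cohomologous torsion-free structure [LW2]. Convergence is also known in some symmetric situations, for example [LL, PS]. Finite-time singularities are known on noncompact manifolds, where they come from homogeneous shrinkers [L2] and from the asymptotically conical shrinkers of Haskins and Nordström [HN], among others. On compact manifolds they were expected [HN], but to my knowledge no example was known; see also [K, §1.1].

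Stolarski [St] and Lee–Zhao [LZ] realised asymptotically conical shrinkers as singularities of compact Ricci and mean curvature flows. In those settings it is easy to close up the end of the shrinker. No such capping procedure is known for closed G₂-structures.

**Previous results on exactness.** Whether a compact 7-manifold can carry an exact G₂-structure is a well-known open problem; see [HJN, §1.1]. The known results are negative. Such a structure has no continuous symmetries [PR], and it cannot be induced by a left-invariant structure on a compact quotient of a Lie group [FMR].

**New results.** Write $\varphi\sim\varphi'$ if the two forms are joined by a path of cohomologous closed G₂-structures. Orient a coassociative submanifold $S$ so that the forms $(v\lrcorner\varphi)|_S$, for $v$ normal to $S$, are self-dual. Compact manifolds have no boundary.

**Theorem A.** *Let $\varphi$ be a closed G₂-structure on a compact manifold $M$. Suppose that $M$ contains a coassociative submanifold $S$ diffeomorphic, as an oriented manifold, to $S^4$ or $\overline{\mathbb{CP}}{}^2$. Then there is a smooth Laplacian flow $\varphi(t)$ on $M$, with $\varphi(0)\sim\varphi$, whose maximal existence time $T$ is finite. Moreover:*

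1. *There are $c,C>0$ such that $\max|\mathrm{Rm}|\le C/(T-t)$ and $\min\mathrm{Scal}\le -c/(T-t)$ for $t$ near $T$.*
2. *After pull-back by time-dependent diffeomorphisms, $\varphi(t)$ converges smoothly on $M\setminus S$ to a closed G₂-structure with one conical singularity. The parabolic blow-ups at $S$ converge smoothly to the Haskins–Nordström shrinker.*

**Theorem B.** *There is a compact simply connected 7-manifold with a torsion-free G₂-structure $\varphi$ of holonomy G₂, and a closed G₂-structure $\varphi'\sim\varphi$, such that the Laplacian flow starting at $\varphi'$ becomes singular in finite time.*

Thus the stability theorem of [LW2] does not extend to the whole path component of a torsion-free structure.

**Theorem C.** *There is a compact 4-manifold $X$ such that, for every compact quotient $Y$ of $\mathrm{SL}(2,\mathbb R)$ by a lattice, $X\times Y$ carries a smooth exact G₂-structure. Consequently every class in $H^3(X\times Y;\mathbb R)$ is represented by a closed G₂-structure.*

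The manifold $X$ is a finite cover of a circle bundle over a hyperbolic 3-manifold. These are circle bundles on which Fenley, Mann and Potrie [FMP] recently disproved Verjovsky's conjecture on Anosov flows.

Theorem C shows that exactness alone does not rule out compact expanding solitons. Their existence is not decided here, and neither is the existence of a closed G₂-structure on $S^7$.

Theorem A is proved in §§3–6 and Theorem B in §7. Theorem C is proved in §8, which depends only on §2.

## 2. Conventions and linear algebra

A 3-form is *positive* if it defines a G₂-structure. This is an open pointwise condition. For a closed positive form put $\tau(\varphi)=d^*\varphi=-{*d*}\varphi$. Then [Br]
$$d{*\varphi}=\tau\wedge\varphi,\qquad \mathrm{Scal}=-\tfrac12|\tau|^2,\qquad \Delta_\varphi\varphi=d\tau .$$
For any 2-form $\mu$ we have $*(\mu\wedge\varphi)=2\pi_7\mu-\pi_{14}\mu$. In particular the first identity determines $\tau$.

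**Lemma 1.** *Let $\mathbb R^7=A\oplus F$ with $\dim A=3$, and let $\alpha_1,\alpha_2,\alpha_3$ be a basis of $A^*$. Let $\kappa_1,\kappa_2,\kappa_3\in\Lambda^2F^*$ be such that the matrix $(\kappa_i\wedge\kappa_j)$ is definite. There is a sign $\varepsilon$, locally constant in the $\kappa_i$, such that*
$$\lambda\,\alpha_1\wedge\alpha_2\wedge\alpha_3+\sum\alpha_i\wedge\kappa_i$$
*is positive exactly when $\varepsilon\lambda>0$. If a term $b\in\Lambda^2A^*\otimes F^*$ is added, the form is positive for all sufficiently large $\varepsilon\lambda$, uniformly for $(\kappa_i,b)$ in compact sets.*

*Proof.* After changes of basis, the $\kappa_i$ are the standard self-dual forms on $\mathbb R^4$. The case $\lambda=0$ is degenerate. Otherwise scale $A^*$ by $|\lambda|^{-1/3}$ and $F^*$ by $|\lambda|^{1/6}$, which reduces to $\lambda=\pm1$. One sign gives the standard positive form and the other gives the split form. The same scaling multiplies $b$ by $|\lambda|^{-1/2}$, so the last claim follows from openness. ∎

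## 3. The shrinker and its insertion into $M$

### 3.1 The model flow

Give $S$ its standard Einstein metric and put $N=\Lambda^2_+S$. Let $\ell$ be the fibre norm. On the unit sphere bundle let $\omega_1$ be the vertical area form and $\omega_2$ a suitable constant multiple of the tautological 2-form. With the normalisations of [HN, HJN], there are 3-forms $\gamma,\hat\gamma$ satisfying
$$d\omega_1=\tfrac12\gamma,\qquad d\omega_2=\gamma,\qquad d\hat\gamma=-2\omega_1\wedge\omega_2-\omega_2^2 .$$
For any radial coordinate $s$ and positive functions $x(s),y(s)$, the form
$$ds\wedge(x^2\omega_1+y^2\omega_2)+xy^2\gamma \tag{1}$$
is positive. Its dual 4-form is $x^2y^2\omega_1\wedge\omega_2+\frac12y^4\omega_2^2-xy^2ds\wedge\hat\gamma$.

It follows, by reparametrising $s$, that
$$d\big(p(\ell)\,\omega_1+q(\ell)\,\omega_2\big)\quad\text{is positive on } N\setminus S\text{ if } p,q,p',q'>0. \tag{2}$$
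The forms $\ell^3\omega_1$ and $\ell\omega_2$ are smooth on $N$. If $p/\ell^3$ and $q/\ell$ are smooth positive functions of $\ell^2$, then the form in (2) is smooth across $S$, and it is positive there by Lemma 1.

For $t\le0$ define $s=s(\ell,t)\ge0$ by $s(s^2-14t)^{2/3}=\ell$, and put
$$B_t=\frac{s^3}{3}\,\omega_1+\Big(\frac{s^3}{12}-\frac32\,ts\Big)\omega_2 .$$
For $t<0$ the function $s/\ell$ is smooth and positive in $(\ell^2,t)$. So $dB_t$ is a complete closed G₂-structure on $N$. It has the form (1) with $x=s$ and $y^2=s^2/4-3t/2$.

The identity $d{*\varphi}=\tau\wedge\varphi$ gives
$$\tau(dB_t)=\frac{s^3}{y^2}\,\omega_1-\frac s2\,\omega_2 .$$
Implicit differentiation gives $\partial_ts=s/y^2$. Hence
$$\partial_tB_t=\tau(dB_t).$$
This is the Laplacian flow generated by the explicit shrinker of [HN].

Put $r=\ell^{3/7}$ and $\rho=(s^2-t)^{1/2}$. Let $D_\lambda$ be fibrewise multiplication by $\lambda^{7/3}$. Then
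$$D_\lambda^*B_{\lambda^2t}=\lambda^3B_t,\qquad B_0=r^3\big(\tfrac13\omega_1+\tfrac1{12}\omega_2\big),$$
so $dB_0$ is a cone.

The family $dB_t$ is smooth and positive on $(N\times(-\infty,0])\setminus(S\times\{0\})$. The dilations $(\xi,t)\mapsto(D_\lambda\xi,\lambda^2t)$ act on this set with compact quotient, and they multiply $r$ and $\rho$ by $\lambda$. Therefore $\rho^2\asymp r^2+|t|$, and **the flow has uniformly bounded geometry to all orders at the parabolic scale $\rho$**.

### 3.2 A normal form near $S$

**Lemma 2.** *In the situation of Theorem A there is $\varphi_1\sim\varphi$ that equals $d(\frac13\ell^3\omega_1+\ell\omega_2)$ on a tubular neighbourhood of $S$, identified with $\{\ell<\ell_1\}\subset N$.*

*Proof.* For a bundle map $j:N\to\Lambda^2T^*S$, let $\Theta_j$ be the 2-form on $N$ whose value at $\xi$ is the pull-back of $j(\xi)$. Thus $\ell\omega_2=\Theta_{j_0}$, where $j_0$ is a multiple of the inclusion. Along $S$, in fibre coordinates for a suitably oriented orthonormal frame $(\epsilon_i)$,
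$$d\big(\tfrac13\ell^3\omega_1+\Theta_j\big)=d\xi_1\wedge d\xi_2\wedge d\xi_3+\sum d\xi_i\wedge j(\epsilon_i). \tag{3}$$

Join the standard metric on $S$ to the metric induced by $\varphi$. This gives a path $j_u$, $0\le u\le1$, of isomorphisms from $N$ onto the corresponding bundles of self-dual forms. By Lemma 1, the form (3) is positive for each $j_u$.

The map $v\mapsto(v\lrcorner\varphi)|_S$ identifies the normal bundle of $S$ with the image of $j_1$. Use this and the exponential map to identify neighbourhoods of $S$ in $M$ and in $N$. Along $S$, the form $\varphi$ is then the right side of (3) for $j=j_1$, with the first term multiplied by a function. That function is positive by Lemma 1. So the straight segment from $d(\frac13\ell^3\omega_1+\Theta_{j_1})$ to $\varphi$ is also positive along $S$.

Concatenating gives a smooth path of closed forms $\psi_u$, $0\le u\le2$, from the desired model $\psi_0$ to $\psi_2=\varphi$. These forms are positive on a fixed closed tube and pull back to zero on $S$. The radial homotopy operator gives primitives $\mu_u$ with $\partial_u\mu_u=O(\ell)$. For a function $u(\ell)$ that is constant near $0$, we therefore have
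$$d\big(\mu_{u(\ell)}\big)=\psi_{u(\ell)}+O(|\ell u'(\ell)|).$$
A logarithmic cutoff has $u=0$ near $S$, $u=2$ near the boundary of the tube, and $|\ell u'|$ as small as we wish. This defines $\varphi_1$. Interpolating linearly between $u$ and the constant $2$ shows that $\varphi_1\sim\varphi$. ∎

The last step is Gromov's local flexibility argument.

### 3.3 The approximate solution

Condition (2) asks only for monotonicity, so we can now insert the cone. Choose $p,q$ on $(0,\ell_1)$ with positive derivatives such that
$$(p,q)=(r^3/3,\;r^3/12)\ \text{ near }0,\qquad (p,q)=(\ell^3/3,\;\ell)\ \text{ near }\ell_1 .$$
Replace $\varphi_1$ in the tube by $d(p\omega_1+q\omega_2)$. The result is a closed G₂-structure $\varphi_*$ on $M\setminus S$ that equals $dB_0$ near $S$.

Multiplying $\varphi$ by a positive constant does not affect Theorem A. After doing so and composing the tube embedding with a dilation, we may assume that $\varphi_*=dB_0$ on $\{0<r\le7\}$. On $M$, a set such as $\{r\ge1\}$ is understood to include the complement of the tube.

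Let $\chi(r)$ equal $1$ for $r\le5$ and $0$ for $r\ge6$. Define
$$\phi_t=\varphi_*+d\big(\chi(B_t-B_0)+t(1-\chi)\,\tau(\varphi_*)\big).$$
This equals $dB_t$ on $\{r\le5\}$, so it extends smoothly over $S$ when $t<0$. On $\{r\ge5\}$ it converges smoothly to $\varphi_*$ as $t\to0$. Hence $\phi_t$ is a closed G₂-structure on $M$ for $-\delta_0\le t<0$, if $\delta_0$ is small.

Moreover $\phi_t\sim\varphi_1$. Indeed, first remove the small term containing $\tau(\varphi_*)$. Then interpolate the functions $(p,q)$ linearly in the tube, using (2).

Finally,
$$\partial_t\phi_t=d\big(\tau(\phi_t)-e\big),\qquad e:=\tau(\phi_t)-\chi\,\tau(dB_t)-(1-\chi)\,\tau(\varphi_*). \tag{4}$$
The error $e$ vanishes on $\{r\le5\}$, is smooth up to $t=0$, and vanishes at $t=0$.

## 4. A parabolic equation for the potential

The following is a version for 2-forms of the DeTurck argument of [BX]; compare [K].

**Lemma 3.** *Let $\phi$ be closed and positive, and let $\beta$ be a 2-form with $h=d\beta$ small. There is a vector field $w$, depending linearly on $h$ and $\nabla h$, such that*
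$$d\tau(\phi+h)-\mathcal L_w(\phi+h)=d\big(\tau(\phi)+L\beta+Q(\beta)\big).$$
*Here $L\beta=-\Delta_\phi\beta+\nabla\phi*d\beta$ is an operator naturally associated with $\phi$, and*
$$Q(\beta)=A(h)*h*\nabla h+A'(h)*h*h*\nabla\phi .$$
*The functions $A,A'$ are universal and smooth, and $*$ between tensors denotes a contraction.*

*Proof.* Write $\pi_1h=f\phi$ and $\pi_7h=*(a\wedge\phi)$. The derivative of $\phi\mapsto*_\phi\phi$ is $*(\frac43\pi_1+\pi_7-\pi_{27})$ [J, §10.3]. So, modulo terms $\nabla\phi*h$, the derivative of $\tau$ in the direction $h$ is
$$d^*\Big(-h+\tfrac73f\phi+2{*(a\wedge\phi)}\Big)\equiv-d^*h+2\,da-\tfrac73\nabla f\lrcorner\phi-6\,\pi_7da .$$
We used $d^*{*(a\wedge\phi)}=-{*(da\wedge\phi)}=da-3\pi_7da$.

The last two terms lie in $\Lambda^2_7$, so their sum is $w\lrcorner\phi$ for a unique $w$. Also
$$-d^*d\beta+2\,da=-\Delta_\phi\beta+d(d^*\beta+2a).$$
Subtract $w\lrcorner(\phi+h)$ from $\tau(\phi+h)$ and apply $d$. The remainder has the stated form because $\tau(\phi+h)$ is linear in $\nabla(\phi+h)$, with coefficients smooth in $h$. ∎

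Let $P=\partial_t-L$, where $L$ is taken with respect to $\phi_t$ on $M$ or $dB_t$ on $N$. By (4) and Lemma 3, if
$$P\beta=e+Q(\beta), \tag{5}$$
then $\hat\varphi_t=\phi_t+d\beta$ satisfies
$$\partial_t\hat\varphi=\Delta_{\hat\varphi}\hat\varphi-\mathcal L_w\hat\varphi. \tag{6}$$
We will solve (5) up to $t=0$ without prescribing the initial value of $\beta$.

## 5. Linear theory

Extend $\rho$ from $\{r\le6\}$ to a positive function on $M\times[-\delta_0,0)$ that is constant on $\{r\ge7\}$ and smooth up to $t=0$ away from $S$.

Fix a small $c>0$. At a point $(x,t)$ take the backward parabolic cylinder of radius $c\rho(x,t)$, intersected with the time domain. Rescale it parabolically by $\rho(x,t)^{-1}$, scaling 2-forms so that their pointwise norms are unchanged. Let $\|u\|_{C^k_\nu}$ be the supremum over $(x,t)$ of $\rho(x,t)^{-\nu}$ times the usual parabolic Hölder norm $C^{k,k/2}$ on this rescaled cylinder. Put
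$$\mathcal X=C^{5/2}_\nu,\qquad\mathcal Y=C^{1/2}_{\nu-2}.$$
We use the standard Schauder and Cauchy theory for parabolic systems.

### 5.1 The model problem

**Proposition 4.** *For some $\nu\in(1,\frac32)$, the operator $P:\mathcal X\to\mathcal Y$ on $N\times(-\infty,0)$ has a bounded right inverse.*

*Proof.* We have $L=-\nabla^*\nabla+A_1\nabla+A_0$ with $|A_j|\le C\rho^{j-2}$. On compact time intervals the metrics are complete with bounded geometry, and the operator $\rho^{-2}P\rho^2$ has bounded coefficients. So on such intervals the Cauchy problem is well posed among forms of growth $O(\rho^2)$.

**Step 1: an exterior estimate.** Let $\Delta_0=\operatorname{div}\operatorname{grad}$. Absorbing the first-order term into $-2|\nabla u|^2$ and using $|\partial_tg|\le C\rho^{-2}$ gives
$$(\partial_t-\Delta_0)|u|^2\le C_0\rho^{-2}|u|^2+\rho^2|Pu|^2 .$$
For $\Lambda\ge1$ and $1\le k\le3$ put
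$$\Omega=\{r^2\ge2\Lambda|t|\},\qquad W_k=r^{2k}+\Lambda t\,r^{2k-2}.$$
On $\Omega$ we have $r\asymp\rho$ and $\frac12r^{2k}\le W_k\le r^{2k}$. Homogeneity gives $|\Delta_0r^m|\le Cr^{m-2}$ there for $0\le m\le6$. Thus
$$(\partial_t-\Delta_0-C_0\rho^{-2})W_k\ge(\Lambda-C)\,r^{2k-2},$$
with $C$ independent of $\Lambda$. Fix $\Lambda\ge C+1$.

Now let $u=O(\rho^2)$ on $N\times[t_0,t_1]$, where $t_1<0$, and let $1\le k\le2$. Suppose that
$$|u|\le a\rho^2\ \text{ at time }t_0,\qquad |u|\le b\rho^k\ \text{ outside }\Omega,\qquad |Pu|\le b\rho^{k-2}.$$
Compare $|u|^2$ on $\Omega$ with $C(a^2W_2+b^2W_k)+\epsilon W_3$ by the maximum principle. The last term controls spatial infinity. Letting $\epsilon\to0$ gives
$$|u|\le C_1(a\rho^2+b\rho^k), \tag{7}$$
where $C_1$ is independent of $t_0$ and $t_1$.

**Step 2: the rescaled evolution operator.** Let $E$ be the Banach space of continuous 2-forms on $N$ with finite norm $\|v\|=\sup\rho^{-2}|v|$, measured at $t=-1$. For $v\in E$ let $u$ solve $Pu=0$ with $u(-1)=v$. For $0<\theta<\frac12$ define
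$$Uv=\theta^{-2}D_\theta^*\,u(-\theta^2).$$
Then $\|Uv\|=\theta^2\sup_{t=-\theta^2}\rho^{-2}|u|$.

Let $Kv$ be the restriction of $u$ to the compact set $\{r^2\le2\Lambda|t|,\ -\frac12\le t\le-\theta^2\}$. By interior estimates, $K$ is a compact operator from $E$ to $C^0$. At $t=-\frac12$ we have $|u|\le C\|v\|\rho^2$. Applying (7) with $t_0=-\frac12$ and $k=2$ gives
$$\|Uv\|\le C_2\theta^2\|v\|+C(\theta)\|Kv\|_{C^0},$$
with $C_2$ independent of $\theta$.

Hence $U$ maps the unit ball into finitely many balls of radius $3C_2\theta^2$. By Nussbaum's formula [N], its essential spectral radius is at most $3C_2\theta^2$. Outside the disc of that radius, the spectrum therefore consists of isolated eigenvalues.

Fix $\theta$ with $3C_2\theta^2<\theta^{3/2}$. Then choose $\nu\in(1,\frac32)$ so that $U$ has no spectrum of modulus $\theta^\nu$. The operator $H=\theta^{-\nu}U$ has no spectrum on the unit circle. Let $\Pi_-$ and $\Pi_+$ be its spectral projections for the inside and the outside of that circle.

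**Step 3: solving $Pu=f$.** For $n\in\mathbb Z$ and $-1\le t\le-\theta^2$ put
$$u_n(t)=\theta^{-n(\nu+2)}D^*_{\theta^n}u(\theta^{2n}t),\qquad f_n(t)=\theta^{-n\nu}D^*_{\theta^n}f(\theta^{2n}t).$$
By self-similarity, $Pu=f$ is equivalent to the equations $Pu_n=f_n$ together with the matching conditions
$$v_{n+1}=Hv_n+z_n,\qquad v_n:=u_n(-1).$$
Here $z_n$ is the rescaled final value of the solution with forcing $f_n$ and zero initial value. Since $|f_n|\le\|f\|_{\mathcal Y}\,\rho^{\nu-2}$, we have $\|z_n\|\le C\|f\|_{\mathcal Y}$.

The geometrically convergent series
$$v_n=\sum_{j<n}H^{n-1-j}\Pi_-z_j-\sum_{j\ge n}H^{n-1-j}\Pi_+z_j$$
solves the matching conditions, with $\|v_n\|\le C\|f\|_{\mathcal Y}$. Negative powers of $H$ are taken on the range of $\Pi_+$. We obtain a solution $u$, linear in $f$, with
$$|u|\le C\|f\|_{\mathcal Y}\,|t|^{(\nu-2)/2}\rho^2 .$$

Outside $\Omega$ we have $\rho^2\asymp|t|$, so $|u|\le C\|f\|_{\mathcal Y}\,\rho^\nu$ there. Apply (7) with $k=\nu$ and $a=C\|f\|_{\mathcal Y}|t_0|^{(\nu-2)/2}$, and let $t_0\to-\infty$. Since $\nu<2$, we have $a\to0$. Thus $|u|\le C\|f\|_{\mathcal Y}\,\rho^\nu$ everywhere. Interior Schauder estimates on the rescaled cylinders now give $\|u\|_{\mathcal X}\le C\|f\|_{\mathcal Y}$. ∎

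Fix this $\nu$. A form $f$ on $N\times[-\delta,0)$ can be extended to $t<-\delta$ by
$$f(x,t)=\zeta\Big(\frac{-\delta-t}{\rho(x,-\delta)^2}\Big)f(x,-\delta),$$
where $\zeta$ is smooth, $\zeta(0)=1$, and $\zeta=0$ on $[1,\infty)$. On the support of the extension, the weights and metrics at times $t$ and $-\delta$ are uniformly comparable. So the extension is bounded on $\mathcal Y$, and by scale invariance its norm is independent of $\delta$.

Proposition 4 therefore gives right inverses $G_N$ on $N\times[-\delta,0)$ that are bounded uniformly in $\delta$.

### 5.2 The problem on $M$

**Proposition 5.** *For small $\delta$, the operator $P:\mathcal X\to\mathcal Y$ on $M\times[-\delta,0)$ has a right inverse $G$ bounded independently of $\delta$.*

*Proof.* Choose a parabolic operator $P'$ on $M\times[-\delta_0,0]$, with smooth coefficients and scalar principal part, that equals $P$ on $\{r\ge1\}$. Let $G'$ solve $P'u=f$ with $u(-\delta)=0$.

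The Schauder estimate for $G'$ is uniform in $\delta$. Since the initial value is zero, it implies the following bound in unweighted parabolic Hölder norms:
$$\|G'f\|_{C^{1/2}}+\|\nabla G'f\|_{C^{1/2}}\le C\delta^{1/4}\|f\|_{C^{1/2}}. \tag{8}$$

Let $\chi_1(r)$ equal $1$ for $r\le3$ and $0$ for $r\ge4$. Let $\chi_2(r)$ equal $0$ for $r\le1$ and $1$ for $r\ge2$. Given $f\in\mathcal Y$, put
$$u_1=\chi_1G_N(\chi_1f),\qquad f'=f-Pu_1,\qquad u_2=\chi_2G'f'.$$
The form $f'$ is supported in $\{r\ge3\}$, and $\|f'\|_{\mathcal Y}\le C\|f\|_{\mathcal Y}$. Weighted and unweighted norms are uniformly equivalent on $\{r\ge\frac12\}$. So $\|u_1+u_2\|_{\mathcal X}\le C\|f\|_{\mathcal Y}$, and
$$P(u_1+u_2)=f+[P',\chi_2]\,G'f'.$$
The commutator has order one. By (8), the last term has norm at most $C\delta^{1/4}\|f\|_{\mathcal Y}$. A Neumann series completes the proof. ∎

## 6. Proof of Theorem A

For $\beta\in\mathcal X$ we have $d\beta=O(\rho^{\nu-1})$ and $\nabla d\beta=O(\rho^{\nu-2})$. Also $\nabla\phi_t=O(\rho^{-1})$. So $Q(\beta)$ has weight $2\nu-3$. This exceeds $\nu-2$, and $\rho$ is bounded on $M$. Hence, for $\beta,\beta'$ of small norm,
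$$\|Q(\beta)-Q(\beta')\|_{\mathcal Y}\le C\big(\|\beta\|_{\mathcal X}+\|\beta'\|_{\mathcal X}\big)\|\beta-\beta'\|_{\mathcal X},$$
uniformly in $\delta$. The properties of $e$ listed after (4) give $\|e\|_{\mathcal Y}\le C\delta^{3/4}$.

For small $\delta$, the map $\beta\mapsto G(e+Q(\beta))$ is therefore a contraction of a ball of radius $C\delta^{3/4}$ in $\mathcal X$. Its fixed point solves (5). Since $|d\beta|$ is uniformly small, $\hat\varphi_t=\phi_t+d\beta$ is positive.

Equation (5) is a quasilinear system whose principal part is a small perturbation of the heat operator. Iterating interior Schauder estimates on the rescaled cylinders shows that $\beta$ is smooth for $t>-\delta$, and that
$$|\nabla^j(\hat\varphi_t-\phi_t)|\le C_j\,\rho^{\nu-1-j}\qquad(j\ge0,\ -\delta/2\le t<0). \tag{9}$$

Let $\Psi_t$ be the flow of $w$ with $\Psi_{-\delta/2}=\mathrm{id}$. It exists on $[-\delta/2,0)$ because $M$ is compact. By (6), $\Psi_t^*\hat\varphi_t$ is a smooth Laplacian flow. Its initial value satisfies
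$$\hat\varphi_{-\delta/2}\sim\phi_{-\delta/2}\sim\varphi_1\sim\varphi .$$

By (6) and (9), $\hat\varphi_t$ converges smoothly on $M\setminus S$ as $t\to0$. The limit differs from the cone $dB_0$ by $O(r^{\nu-1})$, with the corresponding bounds on all derivatives. Since $\nu>1$, estimate (9) also gives
$$\lambda^{-3}D_\lambda^*\hat\varphi_{\lambda^2t}\longrightarrow dB_t\qquad(\lambda\to0),$$
smoothly on compact subsets of $N\times(-\infty,0)$. This proves part 2.

Estimate (9) gives $|\mathrm{Rm}|\le C\rho^{-2}\le C/|t|$. The torsion of $dB_{-1}$ is not identically zero, so the convergence above gives $\min\mathrm{Scal}\le-c/|t|$ for $t$ near $0$. This proves part 1 and shows that the flow cannot be extended to $t=0$. Translating time by $T=\delta/2$ finishes the proof. ∎

## 7. Proof of Theorem B

By Theorem A it suffices to find a coassociative $S^4$ in a compact simply connected manifold with holonomy G₂. We use the following results of Joyce [J].

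- Suppose the singularities of a flat G₂-orbifold $T^7/\Gamma$ are modelled on $\mathbb R^3\times\mathbb C^2/\pm1$ and $\mathbb R\times\mathbb C^3/G$ with $G\subset \mathrm{SU}(3)$. Choose compatible crepant resolutions and Kähler classes. These carry unique Ricci-flat ALE or quasi-ALE Kähler metrics, and the resolved 7-manifold carries torsion-free G₂-structures (Chapters 8, 9 and 11).
- The construction can be made equivariant under an involution $\iota$ that reverses the sign of the 3-form and preserves the resolution data. The 4-dimensional components of the fixed set of $\iota$ are then coassociative (§§10.8 and 12.6).
- The holonomy is G₂ if the fundamental group is finite (§10.2).

**The orbifold.** Let $\mathcal E=\mathbb C/\mathbb Z[i]$ and $T^7=\mathcal E^3\times\mathbb R/\mathbb Z$, with 3-form
$$dx\wedge\tfrac i2\sum dz_j\wedge d\bar z_j+\operatorname{Re}(dz_1\wedge dz_2\wedge dz_3).$$
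Let $G\cong\mathbb Z_2^2$ be the group of even sign changes of the $z_j$. Define
$$\sigma(z,x)=\big(\bar z_1+\tfrac i2,\ \bar z_2+\tfrac i2,\ \bar z_3,\ -x\big),\qquad \iota(z,x)=(z_1,z_2,-z_3,-x).$$
These involutions commute with $G$ and with each other. The group $\Gamma=G\times\langle\sigma\rangle$ preserves the 3-form, and $\iota$ reverses its sign.

The map $z\mapsto-\bar z+i/2$ has no fixed point on $\mathcal E$. So $g\sigma$ has no fixed point when $1\ne g\in G$. The fixed set of $\sigma$ consists of sixteen 3-tori, on which $\operatorname{Im}z_1,\operatorname{Im}z_2\in\{\pm\frac14\}$. They are permuted freely by $G$ and are disjoint from the fixed sets of the nontrivial elements of $G$. The two kinds of singularity can therefore be resolved separately.

**The resolution.** We keep track of $S$, the proper transform of the image of $\{z_3=x=0\}$.

Resolve each $\mathbb C^3/G$ by the toric crepant resolution that is symmetric in the three coordinates. Use the same symmetric Kähler class at every point. The Eguchi–Hanson metrics along the singular curves then match. By uniqueness, the metrics are invariant under conjugation and sign changes. In the toric chart
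$$\big(z_1^2,\ z_2^2,\ z_3/(z_1z_2)\big),$$
the proper transform of $\{z_3=0\}$ is the plane with coordinates $(z_1^2,z_2^2)$. So before dividing by $\sigma$, the proper transform is
$$(\mathcal E/\pm1)\times(\mathcal E/\pm1)=S^2\times S^2 .$$
On each factor $\sigma$ is an antiholomorphic involution with fixed points, hence conjugate to a reflection.

Near a fixed torus of $\sigma$ write $z_j=a_j+ib_j$, and translate coordinates so that the torus is $\{b=x=0\}$. The vector $\partial_{a_3}$ determines a complex structure on the normal space, with coordinates
$$w_1=b_1-ib_2,\qquad w_2=b_3+ix .$$
Blow up $\mathbb C^2/\pm1$ in this complex structure. The involution $\iota$ acts by $(a_3,w_1,w_2)\mapsto(-a_3,w_1,-w_2)$, so it lifts isometrically. The proper transform of $\{w_2=0\}$ is a fibre of $T^*\mathbb{CP}^1$, with coordinate $w_1^2$.

Thus $S$ is a component of the fixed set of $\iota$ in the resolved manifold $M$, and so it is coassociative. It is the quotient of $S^2\times S^2$ by simultaneous reflection of the factors, with the standard smooth structure along the branch torus.

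Split the first factor into an equatorial band and two caps. The caps contribute $D^2\times S^2$ to the quotient. The band contributes $S^1\times\big(([-1,1]\times S^2)/\mathbb Z_2\big)=S^1\times D^3$. These pieces are glued by the identity, so $S\cong S^4$.

**The fundamental group.** The orbifold group acting on $\mathbb R^7$ is generated by elements with fixed points. Indeed, such lifts of elements of $G$ generate $G$ and all lattice translations of $\mathbb C^3$. Such lifts of $\sigma$ also generate the translation in $x$. By Armstrong's theorem [A], $T^7/\Gamma$ is simply connected. The resolutions do not change the fundamental group. So $M$ is simply connected and has holonomy G₂. ∎

## 8. Proof of Theorem C

Notation in this section is independent of §§3–7. We first construct a continuous positive form that is exact as a current, and then smooth it. In a suitable coframe the form is close to a left-invariant closed G₂-structure on $\mathrm{SL}(2,\mathbb R)\times(\mathbb R\ltimes\mathbb R^3)$. Closed G₂-structures on groups of this kind were found by Fino and Raffero [FR]. The 4-manifold, and the flow dual to the form $\eta$ below, come from [FMP].

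### Step 1: a $C^1$ circle action

Let $\Sigma$ be a closed oriented surface of genus at least two. Choose a pseudo-Anosov map that does not have eigenvalue $1$ on $H^1(\Sigma)$. Such maps exist because every integral symplectic matrix is induced by a pseudo-Anosov map [P]. By Thurston's theorem, the mapping torus is a closed hyperbolic manifold $W=\Gamma\backslash\mathbb H^3$. It has $b_1(W)=1$.

The group $\Gamma$ acts minimally on the circle $\partial\pi_1\Sigma$ by orientation-preserving homeomorphisms. By Cannon and Thurston [CT] (see also [BHLM]), there is a continuous, surjective, finite-to-one, $\Gamma$-equivariant map
$$c:S^1\longrightarrow\partial\mathbb H^3 .$$

Let $\nu_x$ be the visual probability measure of $x\in\mathbb H^3$. In the ball model with origin $o$,
$$d\nu_x=\mathcal P(x,\xi)\,d\nu_o,\qquad \mathcal P(x,\xi)=\Big(\frac{1-|x|^2}{|x-\xi|^2}\Big)^2 .$$
The Poisson kernel $\mathcal P$ is harmonic in $x$ for the hyperbolic metric. Define Borel probability measures on $S^1$ by
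$$m_x(A)=\int\frac{\#(A\cap c^{-1}\xi)}{\#\,c^{-1}\xi}\,d\nu_x(\xi).$$
They have no atoms, and they satisfy
$$\gamma_*m_x=m_{\gamma x},\qquad c_*m_x=\nu_x,\qquad dm_x=h(x,\cdot)\,dm_o,\quad\text{where } h(x,p):=\mathcal P(x,c(p)).$$
Their common support is $\Gamma$-invariant, so it is the whole circle.

We may therefore parametrise the circle by $p\in\mathbb R/\mathbb Z$ with $dp=dm_o$. In this coordinate each $\gamma\in\Gamma$ has the continuous positive derivative $h(\gamma^{-1}o,p)$. So the action is $C^1$.

### Step 2: a null-cohomologous 3-form

The space
$$X_0=\Gamma\backslash(\mathbb H^3\times S^1)$$
is a compact oriented $C^1$ manifold, and a circle bundle $\pi:X_0\to W$. Give it a compatible smooth structure. Exterior derivatives of continuous forms are understood distributionally. An identity $da=b$ between continuous forms is invariant under $C^1$ changes of coordinates, so we may compute in the coordinates $(x,p)$.

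Let $d_x$ and $\star$ be the differential and the Hodge star of $\mathbb H^3$. The continuous forms
$$\eta=\tfrac12\,d_x\log h,\qquad\theta=h\,dp,\qquad\sigma=\star\eta\wedge\theta=\tfrac12(\star\, d_xh)\wedge dp$$
are $\Gamma$-invariant, so they descend to $X_0$. Here $\eta$ is the unit covector at $x$ pointing towards $c(p)$. Since $h$ is harmonic in $x$,
$$d\theta=2\eta\wedge\theta,\qquad d\sigma=0. \tag{10}$$

The Euler class of $\pi$ takes the value $\pm\chi(\Sigma)\ne0$ on $\Sigma$. The Gysin sequence therefore gives
$$H^1(X_0;\mathbb R)=\pi^*H^1(W;\mathbb R),\qquad H^2(X_0;\mathbb R)=0 .$$
For any smooth 1-form $\zeta$ on $W$,
$$\int_{X_0}\pi^*\zeta\wedge\sigma=\int_W\Big(\int_{S^1}\langle\zeta,\eta\rangle\,dm_x\Big)d\mathrm{vol}_W=0,$$
because under $m_x$ the covector $\eta$ is uniformly distributed on the unit sphere. By Poincaré duality, **$\sigma$ is exact as a current**.

### Step 3: a coframe

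The oriented plane bundle $\eta^\perp\subset\pi^*T^*W$ has torsion Euler class, since $H^2(X_0;\mathbb R)=0$. This class is the Bockstein of a homomorphism $\pi_1X_0\to\mathbb Q/\mathbb Z$. So the bundle becomes trivial on a connected finite cover $X$. Pull everything back to $X$.

Choose an orthonormal frame $\alpha_1,\alpha_2$ of $\eta^\perp$ with $\alpha_1\wedge\alpha_2=\star\eta$. We can take the frame and its first $x$-derivatives to be continuous. To do so, approximate a continuous unit section by a $C^1$ section of $\pi^*T^*W$, project to $\eta^\perp$, and normalise.

For a constant $R\ge1$ put $\alpha_3=R\theta$. Then $(\eta,\alpha_1,\alpha_2,\alpha_3)$ is a continuous coframe of $X$, and $\alpha_1\wedge\alpha_2\wedge\alpha_3=R\sigma$.

For fixed $p$, take upper half-space coordinates $(z,y)$ with $c(p)=\infty$. Then $\eta=dy/y$ and $\alpha_1+i\alpha_2=e^{i\vartheta}dz/y$ for a local function $\vartheta$. Hence
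$$d_x(\alpha_1+i\alpha_2)=(-\eta+i\,d_x\vartheta)\wedge(\alpha_1+i\alpha_2).$$
Put $F_1=d_x\alpha_1$, $F_2=d_x\alpha_2$ and $F_3=d\alpha_3$. Using (10), we get
$$F_i\equiv\sum_jA_{ij}\,\eta\wedge\alpha_j\pmod{\alpha_1\wedge\alpha_2},\qquad A=\begin{pmatrix}-1&-k&0\\k&-1&0\\0&0&2\end{pmatrix},$$
for a continuous function $k$. All coefficients of the $F_i$ in this coframe are continuous and independent of $R$.

### Step 4: positivity

The manifold $Y$ has a smooth coframe satisfying
$$de_1=-e_2\wedge e_3,\qquad de_2=-e_3\wedge e_1,\qquad de_3=e_1\wedge e_2 .$$
For a constant $\lambda$, consider on $X\times Y$ the continuous form
$$\Phi=\lambda\,\alpha_1\wedge\alpha_2\wedge\alpha_3+\sum_i\big(de_i\wedge\alpha_i-e_i\wedge F_i\big).$$
It equals $\lambda\,\alpha_1\wedge\alpha_2\wedge\alpha_3+\sum_j\alpha_j\wedge\kappa_j+b$, where $b$ is a combination of the forms $\alpha_1\wedge\alpha_2\wedge e_i$ and
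$$\kappa_j=de_j+\sum_iA_{ij}\,\eta\wedge e_i .$$
With $J=\operatorname{diag}(-1,-1,1)$, the matrix of the products $\kappa_i\wedge\kappa_j$ relative to $\eta\wedge e_1\wedge e_2\wedge e_3$ is
$$JA+A^{\mathsf T}J=\operatorname{diag}(2,2,4).$$
This is definite. By Lemma 1, together with compactness and connectedness, we can fix $\lambda$ so that $\Phi$ is positive everywhere. The coefficients of $\Phi$ in the coframe $(\eta,\alpha_i,e_i)$ range over a compact set of positive forms on $\mathbb R^7$ that does not depend on $R$.

### Step 5: exactness and smoothing

Given $\epsilon>0$, choose $C^1$ sections $\tilde\alpha_1,\tilde\alpha_2$ of $\pi^*T^*W$ that are $\epsilon$-close to $\alpha_1,\alpha_2$ together with their first $x$-derivatives. They are obtained by mollifying in $p$ in charts and using a partition of unity. Put $\tilde\alpha_3=\alpha_3$ and
$$\varphi=\lambda R\,\sigma+d\Big(\sum_ie_i\wedge\tilde\alpha_i\Big).$$
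This form is continuous by (10). It is exact as a current by Step 2.

For $i=1,2$ we have
$$d\tilde\alpha_i=d_x\tilde\alpha_i+R^{-1}\alpha_3\wedge h^{-1}\partial_p\tilde\alpha_i .$$
So the coefficients of $\varphi-\Phi$ in the coframe $(\eta,\alpha_i,e_i)$ are bounded by $C\epsilon+C(\epsilon)/R$, with $C$ independent of $\epsilon$ and $R$. Choose $\epsilon$ small and then $R$ large. Then $\varphi$ is positive.

Finally, take any smooth metric on $X\times Y$. The forms $e^{-t\Delta}\varphi$ are smooth and exact, and they converge uniformly to $\varphi$ as $t\downarrow0$. For small $t>0$ they are therefore smooth exact G₂-structures.

If $\varphi_0$ is one of them and $\zeta$ is any smooth closed 3-form, then $\zeta+K\varphi_0$ is positive for large $K$ and represents $[\zeta]$. ∎
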